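# Absolute Continuity of Some Random Continued Fractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons proved that a family of random continued fractions has singular distributions above a critical parameter, and conjectured absolute continuity for all small parameters. We prove the conjecture. In fact, we find the dimension at every parameter and a necessary and sufficient condition for absolute continuity. Below the critical parameter, singularity can occur only at algebraic numbers, and these can accumulate only at the critical parameter itself.

## 1. Introduction

Let $\alpha>0$, and let $X_1,X_2,\dots$ be independent, each equal to $0$ or $\alpha$ with equal probability. Our subject is the law $\mu_\alpha$ of the continued fraction
$$Y:=[1,X_1,1,X_2,\dots]=\lim_n T_{X_1}\circ\cdots\circ T_{X_n}(0),\qquad T_x(y):=\frac{y+x}{1+y+x}.$$
Lyons (2000) introduced it as a simplified model for the conductance of a Galton-Watson tree. The composition above has matrix
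$$\mathbf M_n:=\begin{pmatrix}1&X_1\\1&1+X_1\end{pmatrix}\cdots\begin{pmatrix}1&X_n\\1&1+X_n\end{pmatrix}.$$
With $H$ denoting Shannon entropy, define the Lyapunov exponent and the random walk entropy by
$$\lambda_\alpha:=\lim n^{-1}\,\mathbf E\log\|\mathbf M_n\|,\qquad h_\alpha:=\lim n^{-1}H(\mathbf M_n)\le\log2 .$$

Lyons showed that $\lambda_\alpha$ is strictly increasing, that the solution $\alpha_c$ of $2\lambda_\alpha=\log 2$ lies in $(0.2688,0.2689)$, and that $\mu_\alpha$ is singular for $\alpha>\alpha_c$. He conjectured absolute continuity for every sufficiently small $\alpha$. Simon, Solomyak and Urbański (2001) used transversality to prove absolute continuity for Lebesgue-a.e. $\alpha\in(0.215,\alpha_c)$; we know of no extension of that range. We prove the following.

**Theorem 1.1.** *For every $\alpha>0$, we have $\dim\mu_\alpha=\min\{1,h_\alpha/(2\lambda_\alpha)\}$. The measure $\mu_\alpha$ is absolutely continuous if $h_\alpha>2\lambda_\alpha$ and singular otherwise. For each $\alpha_0<\alpha_c$, it is absolutely continuous for all but finitely many $\alpha\in(0,\alpha_0]$, and any exceptions are algebraic. In particular, $\mu_\alpha$ is absolutely continuous for all sufficiently small $\alpha$, and is singular at $\alpha=\alpha_c$.*

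Exact overlaps do occur below $\alpha_c$. For example, $T_0T_\alpha^2T_0^4T_\alpha=T_\alpha T_0^4T_\alpha^2T_0$ when $5\alpha^2+12\alpha=1$. To control their effect, we allow complex parameters.

**Theorem 1.2.** *For each $\epsilon>0$, only finitely many $z\in\mathbb C$ satisfy $h_z\le\log2-\epsilon$, and they are algebraic.*

Among earlier work, Hochman and Solomyak (2017) proved the dimension formula under exponential separation, which includes algebraic $\alpha$. For affine maps, OpenAI (2026) and Kittle and Kogler (2026) proved the analogous formula without separation. Absolutely continuous stationary measures on the projective line were constructed, under arithmetic hypotheses, by Bourgain (2012) and Kittle (2025).

We borrow several ideas. Section 4 follows the method of Bourgain and Gamburd (2008) and Bourgain (2012). Collecting contributions to one scale from many places in a word, as in Section 5, is the principle of variance summation in Kittle (2025) and Kittle and Kogler (2026). Replacing a transcendental parameter by a nearby algebraic one comes from Breuillard and Varjú (2019).

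Two questions remain. We do not know whether any $\alpha<\alpha_c$ is actually exceptional. Also, Theorem 1.2 is proved by compactness, so it gives no explicit interval free of exceptions.

Section 2 contains basic estimates, and Section 3 proves Theorem 1.2. Section 4 shows that a cluster of nearly equal matrices smooths $\mu_\alpha$, and Section 5 finds such clusters. We prove Theorem 1.1 in Section 6, leaving the case $h_\alpha=2\lambda_\alpha$ to Section 7.

## 2. Preliminaries

Fix $\alpha$ and write $\mu:=\mu_\alpha$, $h:=h_\alpha$, $\chi:=2\lambda_\alpha$. The positive constants $c,C,\kappa$ depend only on $\alpha$ and may change from line to line.

Let $H(\nu;s)$ be the entropy of a measure $\nu$ on $\mathbb R$ for dyadic intervals of length about $e^{-s}$. For $s\ge t$, the difference $H(\nu;s\mid t):=H(\nu;s)-H(\nu;t)$ is concave in $\nu$. By Hochman and Solomyak (2017, Section 3), with no separation hypothesis, $\mu$ is exact dimensional, and its dimension $D$ satisfies
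$$I(X_1,\dots,X_k;Y)=kD\chi, \tag{2.1}$$
where $I$ is mutual information. Thus
$$\Delta(s):=1-H(\mu;s)/s\to1-D .$$
The increments $H(\mathbf M_n)-H(\mathbf M_{n-1})$ decrease to $h$, so $I(X_1,\dots,X_k;\mathbf M_n)\to kh$. Lower semicontinuity of mutual information gives $D\chi\le h$.

We identify a word $g$ in the letters $0,\alpha$ with its matrix $\begin{pmatrix}a_g&b_g\\c_g&d_g\end{pmatrix}\in G:=SL_2(\mathbb R)$ and its linear fractional map. Its length is $|g|$. Put $\ell(g):=2\log d_g\le C|g|$. By induction, $b_g\le d_g$ and $c_g\le|g|d_g$, while $c_g\le d_g/\alpha$ if $g$ ends in $\alpha$. Hence $\|g\|^2$ and $1/g'(y)=(c_gy+d_g)^2$, for $0\le y\le2$, lie between $e^{\ell(g)}$ and $C|g|^2e^{\ell(g)}$. The factor $|g|^2$ can be dropped if $g$ ends in $\alpha$. Also,
$$0\le\ell(g_1g_2)-\ell(g_1)-\ell(g_2)\le2\log(1+|g_1|). \tag{2.2}$$
Cutting a word into blocks of length about $C\epsilon^{-2}$ and using (2.2) and Hoeffding's inequality, we get
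$$\mathbf P\big[|\ell(\mathbf M_n)-\chi n|>\epsilon n\big]\le Ce^{-c\epsilon^4n}\qquad(0<\epsilon<1). \tag{2.3}$$

For any finite stopping time $N$, we have $\mu=\mathbf E[\mathbf M_N\mu]$. For $s\ge0$, let $\mathbf G_s$ be the first $\mathbf M_n$ with $\ell>s$. The value of $\ell$ changes only at letters $\alpha$. A jump after a wait of $k$ letters lies between $2\log(1+\alpha)$ and $2\log(2+\alpha k)$. Thus $\mathbf G_s$ ends in $\alpha$, and summing a geometric series over the values taken before the last jump gives
$$\mathbf E\,e^{\ell(\mathbf G_s)-s}\le C. \tag{2.4}$$

Choose $k$ so that $T_0^k[0,1]$ and $T_\alpha^k[0,1]$ are disjoint. For small $r$, the largest $\mu$-mass of an interval of length $r$ is at most $1-2^{-k}$ times that for length $Cr$. Hence $\mu(J)\le C|J|^\kappa$ for intervals $J$. Put $p_g:=g(0)$ and $q_g:=d_g/(c_g+d_g)$. By induction, $q_g$ is the value at $1$ of the reversed word. So (2.3) gives
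$$\mathbf P[p_{\mathbf M_n}\in J]+\mathbf P[q_{\mathbf M_n}\in J]\le C(|J|^\kappa+e^{-cn}). \tag{2.5}$$

The next lemma uses the nonlinearity of our maps.

**Lemma 2.1.** *Let $S$ be a random word of length $n$. Let $U$ be a traceless matrix and $\phi$ a linear form on traceless matrices, both of norm $1$. For all $x\in\mathbb R$ and $\rho>0$,*
$$\mathbf P\big[|\phi(S^{-1}US)-x|\le\rho\|S\|^2\big]\le C(\rho^\kappa+e^{-\kappa n}).$$

*Proof.* We may assume that $\rho$ is small and that $\rho\ge e^{-\chi n/4}$. Split $S=S_1S_2$ into halves, and use subscripts $1,2$ for their data. Put $u(p):=(p,1)^{\mathsf T}$, $v(q):=(1-q,q)^{\mathsf T}$ and $\sigma_i:=c_i+d_i$. Then
$$S_i=\sigma_i\big(u(p_i)v(q_i)^{\mathsf T}+O(d_i^{-2})\big).$$
Since $S^{-1}=J^{-1}S^{\mathsf T}J$ for the quarter turn $J$, we can write $\phi(S^{-1}US)=\operatorname{tr}(Q'S^{\mathsf T}QS)$ with symmetric $Q,Q'$ of norm comparable to $1$. View these as quadratic forms, and put $\beta(q,p):=v(q)^{\mathsf T}u(p)\in[q,1]$. Then
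$$\phi(S^{-1}US)=\sigma_1^2\sigma_2^2\Big(Q(u(p_1))\,Q'(v(q_2))\,\beta(q_1,p_2)^2+O(d_1^{-2}+d_2^{-2})\Big).$$

By (2.3) and (2.5), outside an event of acceptable probability, $d_i^{-2}\le\rho$ and each of $|Q(u(p_1))|$, $|Q'(v(q_2))|$, $q_1$ is at least $\rho^{1/8}$. Let $E$ be the remaining part of the event in the lemma. On $E$,
$$x=f_1(S_1)f_2(S_2)\,\beta(q_1,p_2)^2\big(1+O(\rho^{1/2})\big)$$
for certain nonvanishing functions $f_1,f_2$.

Take two independent copies of each half. By the Cauchy-Schwarz inequality, all four resulting pairs lie in $E$ with probability at least $\mathbf P[E]^4$. When they do, the factors $f_i$ cancel, and
$$|q_1-q_1'|\,|p_2-p_2'|=|\beta(q_1,p_2)\beta(q_1',p_2')-\beta(q_1,p_2')\beta(q_1',p_2)|\le C\rho^{1/2}.$$
Now apply (2.5). ∎

We also need a quantitative form of continuity of $L^q$ dimensions at $q=1$; compare Shmerkin and Solomyak (2016). For a suitable $C$, put
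$$\Lambda(s):=\exp\big(s\Delta(\sqrt s)+Cs^{15/16}\big).$$

**Lemma 2.2.** *For large $s$, one can discard mass at most $e^{-s^{1/3}}$ from $\mu$ and move the rest by at most $2e^{-s}$ to obtain a smooth density $f_s$ supported in $[0,3/2]$, with $\|f_s\|_2^2\le\Lambda(s)$ and $\|f_s'\|_2^2\le e^{2s}\Lambda(s)$.*

*Proof.* Let $n:=\lfloor\sqrt s/\chi\rfloor$ and $\tau:=s^{-9/16}$. Let $\mathcal P$ send a density on $[0,1]$ to its expected image under $\mathbf M_n$. Write $\mathcal P=\sum_{k\le Cn}\mathcal P_k$ according to the value of $k=\lfloor\ell(\mathbf M_n)\rfloor$. For $f\ge0$, Hölder's inequality gives
$$(\mathcal Pf)^{1+\tau}\le(Cn)^\tau\sum_k(\mathcal P_k1)^\tau\,\mathcal P_k(f^{1+\tau}).$$
Moreover, $\mathcal P_k1(y)\le Cn^2e^k\mu(B(y,e^{-k}))$, and $\mathbf M_n[0,1]$ lies within $e^{-k}$ of $Y$. Therefore
$$\int(\mathcal Pf)^{1+\tau}\le\mathbf E[e^{\tau Z}]\int f^{1+\tau},\qquad Z:=\log\big(Cn^3e^k\mu(B(Y,2e^{-k}))\big).$$

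The last ball has mass at least $2^{-n}$, so $|Z|\le Cn$. Jensen's inequality gives
$$\mathbf E\log\big(\mu(B(Y,e^{-t}))+e^{-t}\big)\le C-H(\mu;t).$$
Take $t=\chi n-n^{7/8}-2$ and use (2.3) with $\epsilon=n^{-1/8}$. This yields $\mathbf EZ\le\chi n\Delta(\chi n)+Cn^{7/8}$. By Hoeffding's lemma, $\log\mathbf Ee^{\tau Z}\le\tau\mathbf EZ+C\tau^2n^2$.

Let $N$ be the least multiple of $n$ with $\chi N\ge s+s^{15/16}$, and put $F:=\mathcal P^{N/n}1$. Iteration gives
$$\log\int F^{1+\tau}\le\tau\big(s\Delta(\sqrt s)+Cs^{15/16}\big).$$
So the part of $F$ where $\log F>s\Delta(\sqrt s)+(C+1)s^{15/16}$ has mass at most $e^{-s^{3/8}}$. Now $F$ is the density of the image under $\mathbf M_N$ of a uniform point. By (2.3), that image is within $e^{-s}$ of $Y$ except with probability $Ce^{-cs^{3/4}}$. Discard both exceptional events and mollify at scale $e^{-s}$. ∎

Give $G$ a left-invariant Riemannian distance. Fix partitions $\mathcal D_t$ of $G$, refining as $t\ge0$ grows, whose cells have diameter at most $e^{-t}$ and such that each ball of radius $e^{-t}$ meets at most $C$ cells. Dyadic cubes in left translates of one chart provide these. Write $\mathcal D_t(g)$ for the cell containing $g$, and $m_n$ for the law of $\mathbf M_n$. For a measure $\theta$ on $G$, put $\theta*\nu:=\int g\nu\,d\theta(g)$.

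## 3. Entropy and the Parameter

In this section, $X_i=\omega_iz$ with $\omega_i\in\{0,1\}$, and we write $\mathbf M_n(z)$ for the product.

For complex $z\ne0$, the two matrices generate an unbounded semigroup with no finite orbit on the projective line. Furstenberg's theory (see Benoist and Quint (2016), Chapter 4) gives the following facts. Almost surely, $n^{-1}\log\|\mathbf M_n(z)\|\to\lambda_z>0$, and all limit points of the normalized matrices have the same one-dimensional range $\xi_z(\omega)$. The law of $\xi_z$ has no atoms and is the unique stationary measure. Finally, $\mathbf M_n(z)(0)\to\xi_z$ in probability. The same holds in a non-archimedean local field of characteristic $0$ when $|z|>1$.

For $z\notin(-\infty,0]$, both maps preserve the sector between the rays through $1$ and $z$, and send it into a set that is bounded locally uniformly in $z$. By Vitali's theorem, $\mathbf M_n(z)(0)$ converges there to an analytic function $Y_\omega(z)$. At $z=1$, the two maps have disjoint images on $[0,(\sqrt5-1)/2]$, so $Y_\omega$ determines $\omega$. In particular, distinct words of the same length give distinct matrices over $\mathbb Z[z]$. Thus $h_z=\log2$ for transcendental $z$.

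*Proof of Theorem 1.2.* We have
$$H(\omega_1\mid\mathbf M_n)=\log2+H(\mathbf M_{n-1})-H(\mathbf M_n)\to\log2-h_z .$$
Suppose that $h_z\le\log2-\epsilon$. By Fano's inequality, for large $n$, any guess of $\omega_1$ from $\mathbf M_n(z)$ fails with probability at least some $\eta=\eta(\epsilon)>0$. The same is true for the Galois conjugates of $z$. Write
$$\Phi_k(y):=T_0^{k-1}T_z(y)=\Big(k+\frac1{z+y}\Big)^{-1},\qquad y_n:=\mathbf M_n(z)(0).$$
If $|z|>4$ and $|y|\le2$, then $|1/\Phi_k(y)-k|<1/2$ and $|\Phi_k(y)|\le2$, so $y_n$ determines $\omega_1$. Hence all conjugates of $z$ have modulus at most $4$.

Choose $k_0$ with $3\cdot2^{-k_0}<\eta$. We claim that $k_0!\,z$ is an algebraic integer. Otherwise, some non-archimedean absolute value has $|kz|>1$ for all $1\le k\le k_0$. Let $\mathcal B:=\{y:|y+z|<|z|\}$. If $\Phi_k(y)\in\mathcal B$, then $|k+1/(z+y)|=1/|z|$. This holds for at most one $k\le k_0$, and for none if $y\notin\mathcal B$. Conditioning on the place of the first $1$ in $\omega$ gives
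$$\sum_{n\le N}\mathbf P[y_n\in\mathcal B]\le N2^{-k_0}+\tfrac12\sum_{n\le N}\mathbf P[y_n\in\mathcal B].$$
If $y\notin\mathcal B$, then $|1/\Phi_k(y)-k|\le1/|z|$, which determines $k\le k_0$. So we can guess $\omega_1$ with error at most $3\cdot2^{-k_0}+o(1)$ on average over $n\le N$. This contradiction proves the claim.

Now suppose that there are infinitely many such numbers $z_j$. By the preceding bounds, their degrees tend to infinity. Pass to a subsequence along which the uniform measures on their conjugates converge to a measure $\varrho$. Since the discriminant of $k_0!\,z_j$ is a nonzero integer,
$$\iint\log|z-z'|\,d\varrho\,d\varrho\ge-\log k_0! .$$
Thus $\varrho$ vanishes on polar sets.

Choose $n_j\to\infty$ so fast that, for every conjugate $z'$ of $z_j$ and every $n\ge n_j/2$, the laws of $\mathbf M_n(z')(0)$ and $\xi_{z'}$ are within $1/j$ in a metric for weak convergence. Sample $\omega,\omega'$ independently given a common value of $\mathbf M_{n_j}(z_j)$. We may assume that $\mathbf P[\omega_1\ne\omega_1']\ge\eta$ and that these couplings converge. From now on, $(\omega,\omega')$ has the limiting law.

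Fix $z\ne0$ in the support of $\varrho$, and conjugates $z_j'\to z$. By uniqueness, the stationary measures at $z_j'$ converge to the one at $z$. Separating off the first $k$ letters, for each fixed $k$, shows that $(\omega,\mathbf M_{n_j}(z_j')(0))$ converges in law to $(\omega,\xi_z(\omega))$. The second coordinate is common to both members of each coupling. Hence $\xi_z(\omega)=\xi_z(\omega')$ a.s.

Consider the locally uniformly bounded subharmonic functions
$$u_n(z):=n^{-1}\log\|\mathbf M_n(z;\omega)^{-1}\mathbf M_n(z;\omega')\|.$$
The leading left singular direction of $\mathbf M_n$ changes by $O(\|\mathbf M_n\|^{-2})$ in one step, so it is within $e^{-2\lambda_zn+o(n)}$ of $\xi_z$. For each $z\neq0$, singular value decomposition therefore gives
$$u_n(z)\to2\lambda_z\mathbf 1_{\{\xi_z(\omega)\ne\xi_z(\omega')\}}\quad\text{a.s.}$$
Distinct analytic functions $Y_\omega,Y_{\omega'}$ agree only countably often. By Fubini's theorem, some pair $\omega\ne\omega'$ thus has $u_n\to2\lambda$ Lebesgue-a.e. and $u_n\to0$ $\varrho$-a.e.

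By the Brelot-Cartan theorem, $\limsup u_n$ agrees with a subharmonic function off a polar set. The function $\lambda_z$ is also subharmonic, being the decreasing limit of $2^{-k}\mathbf E\log\|\mathbf M_{2^k}(z)\|$. Subharmonic functions that agree a.e. agree everywhere. (For these facts, see Ransford (1995), Chapters 2 and 3.) Hence $\lambda_z=0$ for $\varrho$-a.e. $z$, a contradiction. ∎

We return to the fixed parameter $\alpha$.

**Lemma 3.1.** *If $h>D\chi$, there are $A\ge1$ and $\gamma_0>0$ such that, for all large $L$,*
$$H(m_L;\mathcal D_{L^5}\mid\mathcal D_{2L/A})\ge2\gamma_0L.$$

*Proof.* We first show that $H(m_L;\mathcal D_{L^5})\ge hL-o(L)$. For algebraic $\alpha$, distinct matrices of length $L$ are at least $e^{-CL}$ apart by Liouville's inequality, and this suffices.

Let $\alpha$ be transcendental. If two words share a cell, the entries of their difference are integer polynomials of degree at most $L$ and height at most $C^L$, with values at $\alpha$ of size at most $e^{-L^5/2}$. Each nonzero one has a root within $e^{-L^4/2}$ of $\alpha$. Distinct roots of such polynomials are at least $e^{-CL^2}$ apart: apply the root separation bound of Mahler (1964) to the squarefree part of the product of two of them. So all these polynomials have a common root $z_L$, and $z_L\to\alpha$. The cell determines $\mathbf M_L(z_L)$, whose entropy is at least $Lh_{z_L}$. By Theorem 1.2, $h_{z_L}\to\log2$.

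Next, as maps, $g$ is the composition of $y\mapsto p_g+e^{-\ell(g)}y$ with $y\mapsto y/(1+yc_g/d_g)$. Suppose we know $Y$ to within $e^{-\chi L}$ and that $|\ell(\mathbf M_L)-\chi L|\le\epsilon L$. Then any two possible values $g_1,g_2$ of $\mathbf M_L$ satisfy $\|g_1^{-1}g_2\|\le e^{C\epsilon L}$. They occupy at most $e^{C\epsilon L+3t}$ cells of $\mathcal D_t$. Hence
$$H(m_L;\mathcal D_t)\le D\chi L+3t+o(L).$$
Take $A$ large. ∎

## 4. Smoothing by a Cluster

Let $P_\delta$ be the uniform probability density on the $\delta$-ball about the identity. We use the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy (2017, Lemma 4.1), which rests on the product theorem of de Saxcé (2015). We need only the following case.

*Given $\eta,\kappa_1>0$, there is $\beta>0$ such that the following holds for small $\delta$. Let $\Theta$ be a symmetric probability measure on a fixed small neighborhood of the identity in $G$, with $\|\Theta*P_\delta\|_2\ge\delta^{-\eta}$. Suppose that, for all $\rho\ge\delta$, the $\rho$-neighborhood of every proper closed connected subgroup has $(\Theta*\Theta)$-mass at most $\delta^{-\beta}\rho^{\kappa_1}$. Then $\|\Theta*\Theta*P_\delta\|_2\le\delta^\beta\|\Theta*P_\delta\|_2$.*

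**Lemma 4.1.** *For each $K'\ge2$, there are $\zeta,\epsilon\in(0,1/4)$ such that the following holds for large $w$ and all $t\in[w,K'w]$. Let $\theta$ be a probability measure on the $e^{-t}$-ball about the identity that gives mass at most $\tau$ to each ball of radius $e^{-t-\zeta w}$. Let $S$ be a random word of length $n:=\lfloor(t-2\zeta w)/\chi\rfloor$, and call it typical if $|2\log\|S\|-\chi n|\le\zeta w$. Let $\theta^S$ be the image of $\theta$ under $g\mapsto S^{-1}gS$. If $f$ is real, smooth, supported in $[0,2]$, and*
$$\|f\|_2\le1,\qquad\|f'\|_2\le e^{K'w},\qquad\int|\hat f(\xi)|^2\frac{d\xi}{|\xi|}\le e^{-w}, \tag{4.1}$$
*then $\mathbf E\big[\|\theta^S*f\|_2^2;\ S\text{ typical}\big]\le C\tau+e^{-\epsilon w}$.*

*Proof.* Let $\pi(g)f:=\sqrt{(g^{-1})'}\,f\circ g^{-1}$ be the unitary action on $L^2(\mathbb R)$. For typical $S$, the measure $\theta^S$ lies within $Ce^{-\zeta w}$ of the identity. So we may replace the image of the density $f$ under $g$ by $\pi(g)f$, with error $O(e^{-\zeta w})$.

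Expand the square. Pairs at distance at most $e^{-t-\zeta w}$ contribute at most $\tau$. It thus suffices to bound $\langle\pi(\Theta)f,f\rangle$, where $u$ is fixed with $e^{-t-\zeta w}\le\operatorname{dist}(u,1)\le2e^{-t}$, and $\Theta$ is the law of $S^{-1}u^{\pm1}S$ with a fair sign, given that $S$ is typical.

Let $\phi$ be a unit linear form on all $2\times2$ matrices. If its restriction to traceless matrices has small norm, then $|\phi|\ge c$ near the identity. Otherwise, apply Lemma 2.1 to the traceless part $U$ of $u$, noting that $\|U\|\|S\|^2\ge ce^{-4\zeta w}$. In either case, for $\rho\ge\delta:=e^{-2K'w}$,
$$\Theta\{|\phi|\le\rho\}\le Ce^{4\zeta\kappa w}\rho^{\kappa_1},$$
where $\kappa_1>0$ depends on $K'$ but not on $\zeta$. By conditioning on all factors but one, the same bound holds for any fixed convolution power of $\Theta$.

Every proper closed connected subgroup is conjugate into the triangular group or $SO(2)$, and so lies in the kernel of some $\phi$. Take $\eta:=1/(8K')$, and then take $\zeta$ small in terms of the resulting $\beta$. Initially $\|\Theta*P_\delta\|_2\le C\delta^{-3/2}$. Repeated flattening gives an even $k=k(K')$ with
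$$\|\Theta^{*k}*P_\delta\|_2\le e^{w/4}.$$

In a small neighborhood $\mathcal U$ of the identity, write $g$ as a rotation composed with $y\mapsto e^xy+v$. Plancherel's theorem in $v$, followed by integration in $x$ and over rotations, gives
$$\int_{\mathcal U}|\langle\pi(g)f,f\rangle|^2\,dg\le C\|f\|_2^2\int|\hat f(\xi)|^2\frac{d\xi}{|\xi|}\le Ce^{-w}.$$
Also, $\|\pi(P_\delta)f-f\|_2\le Ce^{-K'w}$. Since $\pi(\Theta)$ is self-adjoint,
$$|\langle\pi(\Theta)f,f\rangle|^k\le\langle\pi(\Theta^{*k})f,f\rangle\le Ce^{w/4}e^{-w/2}+Ce^{-K'w}.\qquad∎$$

To apply this, write $f_s=f_s^{\rm lo}+f_s^{\rm hi}$. Here $f_s^{\rm lo}$ is the convolution of $f_s$ with a fixed smooth probability density on $[0,1/2]$, rescaled by $e^{-w}$. Then
$$\|f_s^{\rm lo}\|_2^2+\|(f_s^{\rm lo})'\|_1\le Ce^w, \tag{4.2}$$
and $f_s^{\rm hi}/(C\sqrt{\Lambda(s)})$ satisfies (4.1) when $w\le s\le K'w$.

## 5. Finding Clusters

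Assume that $h>D\chi$, and fix $A,\gamma_0$ from Lemma 3.1. Call $(L,w,T,\gamma)$ *admissible* if
$$L/A\le w\le L^2,\quad 2w\le T\le L^5,\quad\gamma\ge L^{-1/2},\quad H(m_L;\mathcal D_T\mid\mathcal D_{2w})\ge2\gamma L.$$
This entropy may be scattered over many scales. We gather it into one short range by using longer words.

**Proposition 5.1.** *There are $c_0,C_0>0$, depending only on $\alpha$, with the following property. Given admissible parameters, call a word $g$ of length $n\le L^7$ rich if*
$$m_n(\mathcal D_{C_0w}(g))\le e^{-c_0\gamma L}\,m_n(\mathcal D_w(g)).$$
*Let $K$ be a positive integer, let $L$ be large in terms of $K$, and let $\sigma\in[C_0T,L^6]$. Except with probability $e^{-c\gamma Kw/L}+e^{-c\gamma L}$, some $\mathbf M_n$ is rich and satisfies $\sigma\le\ell(\mathbf M_n)\le\sigma+C_0Kw$.*

*Proof.* Cut the first $L^7$ letters into blocks $B_1,\dots,B_{L^6}$ of length $L$. The *type* of a block lists $\lfloor L^6\log x\rfloor$ for its four entries $x$, with $-\infty$ allowed. There are at most $L^C$ types. Choose one block of each type, and let $\ell_i$ be the value of $\ell$ on the product of the representatives of $B_1,\dots,B_i$. Since entries are nonnegative,
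$$|\ell_i-\ell(B_1\cdots B_i)|\le2,\qquad0\le\ell_i-\ell_{i-1}\le CL.$$

For $t\ge0$, join two words of length $L$ if they have the same type, share a cell of $\mathcal D_{2w}$, and are at distance at most $e^{-t}$. Let $[B]_t$ be the component of $B$ in this graph. Its diameter is at most $2^Le^{-t}$. Put
$$\iota_t(B):=\log\big(\#[B]_0/\#[B]_t\big).$$
This is nondecreasing in $t$ and lies in $[0,L]$. The type has entropy $O(\log L)$, and $[B]_{T+L}$ meets at most $C$ cells of $\mathcal D_T$. Hence admissibility gives
$$\mathbf E\,\iota_{T+L}(B_1)\ge\gamma L. \tag{5.1}$$

*Step 1: Choosing blocks.* Let $q:=\lceil w/L\rceil+1$. We make $Kq$ attempts, indexed by $1\le k\le K$ and $1\le r\le q$. For attempt $(k,r)$, put $\sigma_k:=\sigma+kw$, and let $i^*$ be the least $i\equiv r\pmod q$ with $\ell_{i-1}>\sigma_k$. By (2.3), except with probability $e^{-cL}$, all these indices exist. For large $C_0$, they exceed $q$.

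Call $i$ *active* if $i\equiv r\pmod q$ and $q<i\le i^*$. With a large constant $C_1$, put
$$t_i:=\sigma_k-\ell_{i-1}+C_1w\quad(i<i^*),\qquad t_{i^*}:=0 .$$
The *score* of the attempt is
$$\sum_{i\text{ active}}\big(\iota_{t_{i-q}}(B_i)-\iota_{t_i}(B_i)\big).$$
Whether $i$ is active, and the two levels used for it, are determined by earlier blocks. The conditional means of the terms therefore telescope. Since $t_r\ge T+L$, their sum is at least $\gamma L$ by (5.1).

Let $Z_i$ be the total contribution of $B_i$ to all scores. The intervals $[t_i,t_{i-q}]$ with $i<i^*$ have length at most $Cw$ and shift by $w$ when $k$ increases by $1$. Also, $i=i^*$ for at most $C$ values of $k$. Thus $0\le Z_i\le CL$, and
$$\mathbf E[e^{-Z_i/CL}\mid B_1,\dots,B_{i-1}]\le\exp\big(-\mathbf E[Z_i\mid B_1,\dots,B_{i-1}]/(2CL)\big).$$
The resulting supermartingale shows that $\sum Z_i\ge Kq\gamma L/4$ outside a further event of probability $e^{-c\gamma Kq}$. Then some attempt scores at least $\gamma L/4$.

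*Step 2: Resampling.* Fix an attempt, work on the event that $i^*$ exists, and put $W:=B_1\cdots B_{i^*}$. Then $\sigma\le\ell(W)\le\sigma+C_0Kw$. Let $\mathcal F$ record all types, the inactive blocks, and the sets $[B_i]_{t_i}$ for active $i$. Given $\mathcal F$, the active blocks are independent and uniform on these sets. Resample them to get $B_i'$ and $W'$.

With $u_i:=B_i^{-1}B_i'$ and $V_i:=B_{i+1}\cdots B_{i^*}$, we have
$$W^{-1}W'=\prod_{i\text{ active}}V_i^{-1}u_iV_i, \tag{5.2}$$
in increasing order of $i$. By (2.2),
$$2\log\|V_i\|=\sigma_k-\ell_{i-1}+O(w). \tag{5.3}$$
For large $C_1$, each factor in (5.2) is thus within $Ce^{-2w}$ of the identity. For $i=i^*$, this holds because the two blocks share a cell of $\mathcal D_{2w}$. Hence always $\operatorname{dist}(W,W')\le e^{-w}$.

We show that the factors rarely cancel. Let $\Pi_i$ be the part of (5.2) with indices at most $i$, and let $R_i$ be the rest. Then $\Pi_i=V_i^{-1}y_iV_i$, where $y_i:=(B_1\cdots B_i)^{-1}B_1'\cdots B_i'$.

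For active $i<i^*$, write $V_i=SV$, where $S$ consists of the next $q-1$ blocks, all inactive. Given the types, $S$ is independent of $(u_i,y_i,V,R_i)$. For fixed $V$, traceless $U$, and any matrix $Z$, Lemma 2.1 gives
$$\|(SV)^{-1}U(SV)-Z\|\ge e^{-w}\|U\|\,\|SV\|^2 \tag{5.4}$$
except with probability $Ce^{-\kappa w}$ for an unconditioned $S$. Indeed, use a unit form whose composition with conjugation by $V$ has norm at least $c\|V\|^2$.

Summing over $i$ and over the $L^{Cq}=e^{o(w)}$ type sequences of $S$, we may use (5.4), outside an event of probability $e^{-cw}$, for both of the following choices:

- $U$ is the traceless part of $u_i$, and $Z=1-\frac12\operatorname{tr}u_i$;
- $U$ is the traceless part of $y_i$, and $Z=R_i^{-1}-\frac12\operatorname{tr}y_i$.

Near the identity of $G$, the distance to the identity is comparable to the norm of the traceless part. So
$$\|V_i^{-1}u_iV_i-1\|\ge ce^{-w}\|V_i\|^2\operatorname{dist}(B_i,B_i'),\qquad\operatorname{dist}(W,W')\ge ce^{-w}\|\Pi_i-1\|.$$
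These are trivial for $i=i^*$. Each factor of (5.2) is a quotient of consecutive partial products, whence
$$\operatorname{dist}(B_i,B_i')\le Ce^{2w}\|V_i\|^{-2}\operatorname{dist}(W,W').$$

If $C_0$ is large, (5.3) now shows that $W'\in\mathcal D_{C_0w}(W)$ forces $B_i'\in[B_i]_{t_{i-q}}$ for every active $i$. Given the original blocks, the latter has probability $e^{-\text{score}}$. Therefore
$$\mathbf P\big[\text{score}\ge\gamma L/4,\ W'\in\mathcal D_{C_0w}(W)\big]\le e^{-\gamma L/4}+e^{-cw}\le2e^{-2c_0\gamma L}$$
for a suitable $c_0$.

*Step 3: Richness.* Let $E$ be the event that the score is at least $\gamma L/4$ but $W$ is not rich. Given $\mathcal F$, the word $W$ has fixed length and lies in at most $C$ cells of $\mathcal D_w$. By the definition of richness, its non-rich values lie in at most $Ce^{c_0\gamma L}$ cells of $\mathcal D_{C_0w}$. The Cauchy-Schwarz inequality gives
$$\mathbf P[E]^2\le Ce^{c_0\gamma L}\,\mathbf P[E,\ W'\in\mathcal D_{C_0w}(W)]\le Ce^{-c_0\gamma L}.$$
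Sum over the attempts. ∎

**Corollary 5.2.** *Fix $K'\ge C_0$, and take admissible parameters with $L$ large. Let $N$ be a stopping time, and let $\mathcal A$ be an event determined by the first $N$ letters on which $\mathbf M_N$ is rich. Apart from mass $e^{-\epsilon\gamma L}$, the law of $\mathbf M_N$ restricted to $\mathcal A$ is a positive combination of "clusters" $g\theta$. Here $g$ is a value of $\mathbf M_N$ on $\mathcal A$, and $\theta$ is as in Lemma 4.1 with $t\le C_0w$. For $w\le s\le K'w$, each cluster satisfies*
$$\mathbf E\big[\|\theta^S*f_s^{\rm hi}\|_2^2;\ S\text{ typical}\big]\le e^{-\epsilon\gamma L}\Lambda(s). \tag{5.5}$$
*The number $\epsilon>0$ depends only on $\alpha$ and $K'$.*

*Proof.* Take $\zeta$ from Lemma 4.1 and put $b:=\zeta c_0\gamma L/C_0$. For each rich $g$ of length $n$, choose $t\in\{w,w+\zeta w,\dots\}$ with $t<C_0w$ and
$$m_n(\mathcal D_{t+\zeta w}(g))\le e^{-b}m_n(\mathcal D_t(g)).$$
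Group the stopped words by $(n,t,\mathcal D_t(g))$. Discard groups of probability less than $e^{-b/2}m_n(\mathcal D_t(g))$; their total mass is $O(L^7e^{-b/2})$. Normalizing a remaining group and translating it to the identity gives $\theta$ with $\tau\le Ce^{-b/2}$. Apply Lemma 4.1. ∎

## 6. Proof of Theorem 1.1

We continue to assume that $h>D\chi$, and show that $D=1$ and that $\mu$ is absolutely continuous.

**Dimension.** Suppose that $D<1$. Use the admissible parameters $w=L/A$, $T=L^5$, $\gamma=\gamma_0$. Choose $K'$ with $(1-D)(K'-C_0)\ge2$, and put $v:=K'w$.

Consider a cluster $g\theta$, with $S$ of length $n$ as in Lemma 4.1, and let $s:=v-\chi n$. Then $(1-D)s\ge2w$ and $\Lambda(s)=e^{(1-D)s+o(L)}$. By (4.2), (5.5) and Markov's inequality, there is $\epsilon_1>0$ such that, with probability $1-o(1)$,
$$\|\theta^S*f_s\|_2^2\le e^{(1-D)s-3\epsilon_1L}.$$
A probability density $F$ satisfies $H(F;s)\ge s-\log\|F\|_2^2-C$. Hence Lemma 2.2 gives $H(\theta^S*\mu;s)\ge Ds+3\epsilon_1L-o(L)$.

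Now $\theta*\mu=\mathbf E[S(\theta^S*\mu)]$. With probability $1-o(1)$, the map $S$ scales the support of $\theta^S*\mu$ by $e^{-\chi n+o(L)}$. Also, $\theta$ moves points by at most $Ce^{-\chi n}$. Concavity therefore gives
$$H(\theta*\mu;v)\ge H(\mu;\chi n)-C+\mathbf E\,H\big(S(\theta^S*\mu);v\mid\chi n\big)\ge Dv+2\epsilon_1L. \tag{6.1}$$

Fix $K$ so large that Proposition 5.1 succeeds with probability at least $1/2$. For each $\sigma\in[L^6/2,L^6]$, there is then $\sigma'=\sigma+O(L)$ such that a rich prefix with $\ell\in[\sigma'-\epsilon_1L,\sigma']$ occurs with probability at least $p$, where $p>0$ is independent of $L$. Stop at the first such prefix or at $\mathbf G_{\sigma'}$, whichever comes first.

By (6.1), each resulting cluster satisfies
$$H(g\theta*\mu;\sigma'+v\mid\sigma')\ge Dv+\epsilon_1L-o(L).$$
Each value $g$ of $\mathbf G_{\sigma'}$ satisfies
$$H(g\mu;\sigma'+v\mid\sigma')\ge H(\mu;v)-C-C(\ell(g)-\sigma').$$
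By concavity and (2.4), $H(\mu;\sigma'+v\mid\sigma')\ge Dv+p\epsilon_1L/2$.

Stopping only at $\mathbf G_x$ shows likewise that $H(\mu;x+y\mid x)\ge Dy-o(L)$ for all $x\ge0$ and $0\le y=O(L)$. Partition $[L^6/2,L^6]$ into $O(L^5)$ intervals of length $O(L)$, including a number proportional to $L^5$ of the intervals $[\sigma',\sigma'+v]$. Adding the estimates contradicts $H(\mu;s)/s\to D$. Thus $D=1$.

**Roughness.** For $s\ge0$, call $\phi\in C^1[0,1]$ an *$s$-test function* if $|\phi|\le e^{-s}$, $|\phi'|\le1$, and $\phi'$ is $e^s$-Lipschitz. Put
$$\mathcal R_s(\nu):=\sup_\phi\Big|\int\phi'\,d\nu\Big|,\qquad R(s):=\mathcal R_s(\mu),$$
and set $R(s):=1$ for $s<0$. Then $R(s)\ge e^{-s}$ and $R(s-x)\le e^xR(s)$ for $s,x\ge0$.

Suppose that $g$ ends in $\alpha$ and $s\ge\ell(g)$. For an $s$-test function $\phi$, the function $\psi:=(\phi\circ g)/g'$ is $C$ times an $(s-\ell(g))$-test function, and $|\psi'-\phi'\circ g|\le Ce^{\ell(g)-s}$. Hence
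$$\mathcal R_s(g\mu)\le CR(s-\ell(g)). \tag{6.2}$$
This is trivial for $s<\ell(g)$. Stopping at $\mathbf G_{s'-s}$ and using (2.4), we get
$$R(s')\le CR(s)\qquad(s'\ge s\ge0). \tag{6.3}$$

Let $F_k$ be the density obtained by averaging $\mu$ over a uniformly shifted dyadic grid of mesh $2^{-k}$. With $r=2^{-k-1}$, duality gives
$$\mathbf E\|F_{k+1}-F_k\|_1=\frac1{2r}\int\big|\mu[x,x+r)-\mu[x-r,x)\big|\,dx\le2R(\log(1/r)). \tag{6.4}$$
Thus it suffices to prove that $R(s)=O(s^{-2})$. A coin of bias $p$ has entropy at least $\log2-|2p-1|$, so (6.4) also gives
$$s\Delta(s)\le C+C\sum_{1\le k\le2s}R(k\log2). \tag{6.5}$$

**A recursion.** We claim that, for fixed $K$, admissible parameters and large $L$,
$$R(CKT)\le Ce^{-c\gamma Kw/L}R(w)+e^{-L^{1/4}}+e^{-\epsilon\gamma L}\Lambda(K'w), \tag{6.6}$$
where $K':=C_0K+C_0+4$. Here $\epsilon$ depends on $K$, but $c,C$ do not.

Put $\sigma:=C_0T$, $\sigma_+:=\sigma+C_0Kw$ and $s^*:=\sigma_++(C_0+3)w$. Let $\phi$ be an $s^*$-test function. Stop at the first rich prefix with $\ell\in[\sigma,\sigma_+]$, or at $\mathbf G_{\sigma_+}$ if there is none. By Proposition 5.1, (2.4), (6.2) and (6.3), the second case contributes at most
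$$C(e^{-c\gamma Kw/L}+e^{-c\gamma L})R(w)+Ce^{-w}$$
to $|\int\phi'\,d\mu|$.

In the first case, apply Corollary 5.2. For each cluster, write $g\theta*\mu=\mathbf E[g\theta*S\mu]$, discard atypical $S$, and replace $\mu$ by $f_s$ with $s:=K'w$. The error is at most $o(e^{-L^{1/4}})+2e^{s^*-\sigma-s}$, which is $o(e^{-L^{1/4}})$.

For $g_1$ in the support of $g\theta$, put $g_2:=g_1S$. Then $\ell(g_2)\le\sigma_++C_0w+C\log L$. Integration by parts and (4.2) give
$$\Big|\int(\phi'\circ g_2)f_s^{\rm lo}\Big|=\Big|\int(\phi\circ g_2)\,(f_s^{\rm lo}/g_2')'\Big|\le L^Ce^{-2w}.$$
The remaining signed measure is $gS(\theta^S*f_s^{\rm hi})$. Its total variation equals $\|\theta^S*f_s^{\rm hi}\|_1\le C\|\theta^S*f_s^{\rm hi}\|_2$. Now (5.5) and (6.3) prove (6.6).

**Iteration.** We use (6.6) twice. First take $w=L/A$, $T=L^5$ and $\gamma=\gamma_0$. Since $D=1$, we have $\Lambda(K'w)=e^{o(L)}$. For large fixed $K$, this gives
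$$R(L^6/A)\le6^{-4}R(L/A)+Ce^{-L^{1/4}}.$$
Iterating and using (6.3), we get $R(s)=O(\log^{-3}s)$. By (6.5), $\Delta(s)=O(\log^{-3}s)$.

Now let $j:=\lceil2\log_2\log L\rceil$. For $0\le i\le j$, consider
$$w=2^iL/A,\qquad\gamma=\frac{\gamma_0}{2(i+1)^2},\qquad T=\begin{cases}4w&\text{if }i<j,\\L^5&\text{if }i=j.\end{cases}$$
The intervals $[2w,T]$ partition $[2L/A,L^5]$. By Lemma 3.1, one of these choices is admissible. For that choice,
$$\log\Lambda(K'w)=O(L/\log L)=o(\gamma L),$$
so the last term of (6.6) is at most $e^{-L^{1/4}}$.

Put $L':=\lceil ACKT\rceil\in[2L,L^6]$. The coefficient of $R(w)$ in (6.6) is at most $C\exp(-cK2^i/(i+1)^2)$. If $i<j$, then $L'/L\le CK2^i$. If $i=j$, the coefficient is smaller than every negative power of $L$. For large fixed $K$, both cases give
$$R(L'/A)\le\tfrac12(L/L')^{12}R(L/A)+Ce^{-L^{1/4}}.$$
Thus $L^{12}R(L/A)$ stays bounded under iteration of $L\mapsto L'$. Since $L'\le L^6$, (6.3) gives $R(s)=O(s^{-2})$. Hence $\mu$ is absolutely continuous.

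**Conclusion.** We always have $D\le\min\{1,h/\chi\}$, and we have shown that $D<h/\chi$ implies $D=1$. This is the dimension formula. If $h>\chi$, then $h>D\chi$, so $\mu$ is absolutely continuous. If $h<\chi$, then $D<1$, so $\mu$ is singular. The case $h=\chi$ is Proposition 7.1 below.

Finally, a singular parameter $\alpha\le\alpha_0<\alpha_c$ has $h_\alpha\le2\lambda_{\alpha_0}<\log2$, so Theorem 1.2 applies. At $\alpha_c$, we have $h\le\log2=\chi$. ∎

## 7. The Critical Case

The following proof is a zooming argument of the kind familiar from Mostow rigidity.

**Proposition 7.1.** *If $h=\chi$, then $\mu$ is singular.*

*Proof.* The absolutely continuous and singular parts of $\mu$ are both stationary, so one of them vanishes. Suppose that $\mu$ is absolutely continuous. Since $\chi\le\log2$, we have $\alpha\le\alpha_c<1/2$. Hence the positive fixed point $M$ of $T_\alpha$ exceeds $\alpha$. The measure $\mu$ is carried by $[0,M]$.

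Code a point $y\in(0,M)$ by applying $T_0^{-1}$ when $y<T_0M$ and $T_\alpha^{-1}$ otherwise. The orbit stays in $(0,M)$ and uses both letters infinitely often. So there are arbitrarily long words $g$, ending in $\alpha$, with
$$g^{-1}(y)\in(0,T_0M). \tag{7.1}$$
These words have bounded distortion. They map the set where the density of $\mu$ is positive into itself, up to null sets. Thus the complement of that set has no density point in $(0,M)$, and $\mu$ is equivalent to Lebesgue measure on $[0,M]$.

There is a ring homomorphism from $\mathbb Z[\alpha]$ to a local field $\mathbb K$ of characteristic $0$ that sends $\alpha$ to some $\tilde\alpha$ with $|\tilde\alpha|>1$. For transcendental $\alpha$, take $\tilde\alpha=2\in\mathbb R$; otherwise use the product formula. Tildes will denote images under this homomorphism.

The pair $(Y,\xi_{\tilde\alpha})$ is a limit in probability of functions of $\mathbf M_n$. By lower semicontinuity and (2.1),
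$$I(X_1,\dots,X_k;Y,\xi_{\tilde\alpha})\le kh=k\chi=I(X_1,\dots,X_k;Y).$$
So, given $Y$, the variable $\xi_{\tilde\alpha}$ is independent of the sequence that determines it. Hence $\xi_{\tilde\alpha}=\Psi(Y)$ for a measurable $\Psi$, all of whose level sets are null. Almost everywhere on $[0,M]$,
$$\Psi\circ T_0=T_0\circ\Psi,\qquad\Psi\circ T_\alpha=T_{\tilde\alpha}\circ\Psi. \tag{7.2}$$
Consequently, $\Psi(y+\alpha)=\Psi(y)+\tilde\alpha$ a.e. on $[0,M-\alpha]$. With $P(y):=\alpha+T_0(y-\alpha)$, it follows that $\Psi\circ P=\tilde P\circ\Psi$ a.e. on $[\alpha,M]$.

Apply (7.1) to $y=\alpha$ to get words $g_n$ of increasing length with $z_n:=g_n^{-1}(\alpha)\to z<M$. The map $Q_n:=g_n^{-1}Pg_n$ translates the coordinate $1/(y-z_n)$ by $g_n'(z_n)$, which tends to $0$. Also, $\Psi\circ Q_n=\tilde Q_n\circ\Psi$ a.e. on $[z_n,M]$.

Let $U_t$ translate $1/(y-z)$ by $t\ge0$. Choose integers $k_n$ with $k_ng_n'(z_n)\to t$. By Lusin's theorem,
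$$\tilde Q_n^{k_n}\circ\Psi\to\Psi\circ U_t\quad\text{in measure on }(z,M).$$
A linear fractional map is determined, continuously, by its values at three points. So $\tilde Q_n^{k_n}$ converges in $PGL_2(\mathbb K)$ to a unipotent element $\tilde U_t$ with $\Psi\circ U_t=\tilde U_t\circ\Psi$. For the same reason, $t\mapsto\tilde U_t$ is a continuous homomorphism on $[0,\infty)$. It is not constant, since $\Psi$ is not a.e. constant on $(z,M)$.

Therefore $\mathbb K$ is not totally disconnected, and we may take $\mathbb K\subseteq\mathbb C$. In suitable projective coordinates, both $U_t$ and $\tilde U_t$ are translation by $t$. Thus $\Psi$ agrees a.e. on $(z,M)$ with a linear fractional map. This interval contains $T_\alpha^k(0,M)$ for large $k$, so by (7.2) the same holds on $(0,M)$.

This map commutes with $T_0$, so it has the form $y\mapsto y/(1+xy)$. It also conjugates translation by $\alpha$ to translation by $\tilde\alpha$. Hence $x=0$ and $\tilde\alpha=\alpha$, contradicting $|\tilde\alpha|>1$. ∎
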